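\documentclass[10pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{closedthm}{Theorem \ref{T:closed}}
\newtheorem*{knotthm}{Theorem \ref{T:knot}}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\mathrm{vol}}
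\newcommand{\sys}{\mathrm{sys}}
\newcommand{\Ric}{\mathrm{Ric}}

\title{Hyperbolic $3$--manifolds and knot complements with long systoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct closed arithmetic hyperbolic $3$--manifolds of arbitrarily large volume $V$ whose systole length is at least $(\frac23+\frac1{1000})\log V$. This exceeds the rate $\frac23\log V$ of principal congruence covers and answers a question of Lakeland and Leininger. We then show that the coefficient $\frac23$ is also exceeded by manifolds with one cusp. These are complements of knots in closed hyperbolic $3$--manifolds of nearly the same volume.
\end{abstract}

\section{Introduction}

The \emph{systole length} $\sys(M)$ of a finite volume hyperbolic manifold $M$ is the least length of a closed geodesic in $M$. A basic problem is to decide how large it can be in terms of the volume $V$. For a closed hyperbolic $3$--manifold, the volume of an embedded ball gives $\sys(M)\le\log V+O(1)$. For manifolds with cusps, upper bounds are due to Adams and Reid \cite{AR}, Gendulphe \cite{Ge}, Lakeland and Leininger \cite{LL}, and Sabourau \cite{Sab}.

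The examples with the longest systoles come from arithmetic. Buser and Sarnak \cite{BS} showed that principal congruence covers give surfaces of genus $g$ and systole length at least $\frac43\log g-O(1)$. The analogue in dimension three is the following \cite{KSV}.

\begin{thm}[Katz--Schaps--Vishne]\label{T:KSV}
There are closed hyperbolic $3$--manifolds $M_j$ with $\vol(M_j)\to\infty$ and $\sys(M_j)\ge\frac23\log\vol(M_j)-O(1)$.
\end{thm}

Principal congruence subgroups of Bianchi groups give the same rate for manifolds with many cusps \cite{LL}. For the sharpness of such rates among principal congruence covers, see Makisumi \cite{Mak} and Murillo \cite{Mur}. Lakeland and Leininger asked whether any sequence of hyperbolic $3$--manifolds achieves a coefficient larger than $\frac23$ \cite[end of Section 3]{LL}. To our knowledge none has been found, with or without cusps. We show that the answer is yes in both cases.

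\begin{thm}\label{T:closed}
There are closed, orientable, arithmetic hyperbolic $3$--manifolds $M_j$ with $\vol(M_j)\to\infty$ and
\[ \sys(M_j)\ge\left(\frac23+\frac1{1000}\right)\log\vol(M_j). \]
\end{thm}

\begin{thm}\label{T:knot}
There are a constant $\varepsilon>0$, closed orientable hyperbolic $3$--manifolds $M_j$ with $\vol(M_j)\to\infty$, and hyperbolic knots $K_j\subset M_j$, such that $\vol(M_j\setminus K_j)=(1+o(1))\vol(M_j)$ and
\[ \sys(M_j\setminus K_j)\ge\left(\frac23+\varepsilon\right)\log\vol(M_j\setminus K_j). \]
\end{thm}

The main theorem of \cite{LL} bounds the systole length of any hyperbolic link complement in a closed hyperbolic manifold of volume $V$ by $\frac43\log V+O(1)$. By Theorem \ref{T:knot}, the coefficient in such a bound cannot be lowered to $\frac23$, even for knots. We do not determine the optimal coefficient, and we have not tried to optimize our constants.

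The proof of Theorem \ref{T:closed} starts by relaxing the condition $\gamma\equiv1$ to $\gamma\equiv\pm1$, with an independent sign at each of $\omega$ primes. This divides the volume by about $2^\omega$. It also allows $2^\omega$ times as many traces, and ordinarily the loss in systole length outweighs the gain. We arrange that a single linear expression in the trace and its complex conjugate is highly divisible for \emph{every} choice of signs, and is nonzero because of an inequality at a real place. The signs then cost nothing. To make $2^\omega$ a power of the volume we work in a class field tower with many small primes, obtained by the method of Hajir, Maire and Ramakrishna \cite{HMR}. Such towers play the same amplifying role in the recent disproof of the unit distance conjecture by a team at OpenAI, in the form given by Sawin \cite{Saw}. Class field towers were used earlier to count lattices by Belolipetsky and Lubotzky \cite{BL}.

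This method cannot produce cusps directly, since a non-cocompact arithmetic Kleinian group is defined over a quadratic field. For Theorem \ref{T:knot} we drill a geodesic out of a closed manifold. Paths can take shortcuts through the new cusp, so we need the distance between lifts of the geodesic to be almost as large as the systole length. For a shortest geodesic one is only guaranteed half of this. We construct a suitable geodesic by cutting our closed examples along totally geodesic surfaces and joining the pieces in a cycle. The drilling is controlled by a stability theorem of Hamenst\"adt and J\"ackel \cite{HJ}, which is not needed for Theorem \ref{T:closed}.

Section \ref{S:prelim} collects the results we quote, and Section \ref{S:closed} proves Theorem \ref{T:closed}. In Section \ref{S:knots} we deduce Theorem \ref{T:knot} from the existence of geodesics with large tubes, which are constructed in Section \ref{S:tubes}.

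\section{Preliminaries}\label{S:prelim}

For a number field $k$ we write $O_k$ for the ring of integers and $\Delta_k$ for the absolute value of the discriminant. The absolute norm of an ideal or element is denoted $\Nm$. It is always taken in the field where that ideal or element was defined.

Our reference for arithmetic Kleinian groups is \cite{MR}. Suppose $k$ has exactly one complex place and at least one real place. Let $B$ be a quaternion algebra over $k$ ramified at all real places, let $\fb$ be the product of the finite primes at which $B$ ramifies, and let $\cO\subset B$ be a maximal order. The group $\cO^1$ of elements of reduced norm one acts cocompactly on $\HH^3$, and
\begin{equation}\label{E:covol}
\vol(\HH^3/\cO^1)=\frac{\Delta_k^{3/2}\,\zeta_k(2)}{(4\pi^2)^{[k:\bQ]-1}}\prod_{\fP\mid\fb}(\Nm\fP-1).
\end{equation}
For a nonzero ideal $\fa\subset O_k$, the group of norm one elements of $\cO/\fa\cO$ has order at most
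\begin{equation}\label{E:order}
\Nm(\fa)^3\prod_{\fP\mid\fb}\left(1+\Nm\fP^{-1}\right).
\end{equation}
If $\gamma\in\cO^1$, then $\tr\gamma$ lies in $[-2,2]$ at every real place. We have $\nrd(\gamma\mp1)=2\mp\tr\gamma$. As $B$ is a division algebra, $\tr\gamma=2$ only for $\gamma=1$. The same identity gives the congruence underlying \cite{BS,KSV}:
\begin{equation}\label{E:trace}
\gamma\equiv\pm1 \pmod{\fa\cO}\quad\Longrightarrow\quad\tr\gamma\equiv\pm2\pmod{\fa^2}.
\end{equation}

The fields we need are supplied by a standard argument; compare \cite{HMR,Saw}.

\begin{lem}\label{L:tower}
Let $T$ consist of the first $m\ge2$ odd primes. Let $S_0$ be a set of primes congruent to $13$ or $17$ modulo $20$, disjoint from $T$, with $|S_0|+2m\le(m-1)^2/4$. Then there are totally real fields $F$ of arbitrarily large degree $n$ such that $\sqrt5\in F$, the prime $2$ is unramified in $F$,
\[ \log\Delta_F\le\frac n2\sum_{p\in T}\log p, \]
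and each $p\in S_0$ factors in $F$ into $n/2$ distinct primes of norm $p^2$.
\end{lem}

\begin{proof}
Consider the Galois group of the maximal totally real pro-$2$ extension of $\bQ$ unramified outside $T$. Counting real quadratic subfields shows that its generator rank is $m-1$. By Shafarevich's bound its relation rank is at most $m$; see \cite[Chapter 11]{Ko}. Impose as further relations the square of a generator of the tame inertia group at each $p\in T$, and the square of a Frobenius element at each $p\in S_0$. The quotient still has generator rank $m-1$, and it has at most $(m-1)^2/4$ relations. It is therefore infinite by the Golod--Shafarevich theorem \cite[Chapter 7]{Ko}.

Let $F$ be a finite Galois subextension of the corresponding field, containing $\sqrt5$. Ramification is tame with index at most $2$, which gives the discriminant bound. A prime of $S_0$ is unramified with residue degree at most $2$, and it is already inert in $\bQ(\sqrt5)$.
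\end{proof}

For the explicit constant we use two estimates on primes. The first is $\sum_{p\le x}\log p<1.01624\,x$ \cite{RS}. For the second, let $\Theta(x)$ be the sum of $\log p$ over the primes $p\le x$ congruent to $13$ or $17$ modulo $20$. Ramar\'e and Rumely \cite[Theorem 2]{RR} bound the error in each residue class by $2.072\sqrt x$ for $x\le10^{10}$, so
\begin{equation}\label{E:RR}
|\Theta(x)-x/4|\le4.15\sqrt x\qquad(0\le x\le10^{10}).
\end{equation}

Finally, we need the following special case of \cite[Theorem 2]{HJ}.

\begin{thm}[Hamenst\"adt--J\"ackel]\label{T:HJ}
For every $\eta>0$ there is $\eta'>0$ with the following property. Let $\bar g$ be a complete finite volume metric on an orientable $3$--manifold, with sectional curvatures in $[-1-\eta',-1+\eta']$ and $|\nabla\Ric|\le1$. Suppose that $\bar g$ has constant curvature $-1$ outside a compact subset of the thick part, and that $\int|\Ric+2\bar g|^2\le\eta'$. Then there is a hyperbolic metric which is $(1+\eta)$--bilipschitz to $\bar g$.
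\end{thm}

To obtain this form, take $\delta=\frac12$ and $b=\frac32$ in their statement. Their condition on the thin part holds trivially. Their weighted integral is at most the unweighted one, because the integrand is supported in the thick part. It is important that $\eta'$ does not depend on the volume.

\section{Systole Bounds}\label{S:closed}

Let $F\subset\bR$ be a field of degree $n$ given by Lemma \ref{L:tower}. Let $S\subset S_0$, and let $\Pi$ be the product of the primes in $S$. Put $\varphi=(1+\sqrt5)/2$. By Minkowski's theorem there is a nonzero $\xi\in O_F$ with
\begin{equation}\label{E:xi}
|\sigma(\xi)|\le10^{-7}\ \text{ for all embeddings }\sigma\ne\mathrm{id},\qquad 10^{7(n-1)}\le|\xi|\le10^{7(n-1)}\Delta_F^{1/2}.
\end{equation}
The lower bound follows from $|\Nm\xi|\ge1$. Much as in \cite{BL}, we set
\[ d=1-\varphi\xi^2,\qquad\theta=\sqrt d,\qquad k=F(\theta). \]
Since $d$ is negative and its other conjugates are positive, $k$ has one complex place and $2(n-1)$ real places. We write $x\mapsto\bar x$ for the nontrivial automorphism of $k/F$, which is complex conjugation at the complex place. Let $\fd$ be the product of the odd primes of $F$ that ramify in $k$. As $2$ is unramified in $F$,
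\begin{equation}\label{E:disc}
\Delta_k\le8^n\Delta_F^2\,\Nm(\fd),\qquad\Nm(\fd)\le|\Nm d|\le2^n\xi^2.
\end{equation}

Both of our theorems rest on the next proposition. Its point is the factor $2^{-\omega}$, which appears in the volume bound and has no counterpart in the systole bound.

\begin{prop}\label{P:main}
There is an ideal $\fq\subset O_k$ with $\Nm(\fq)\le(250\,\Pi^2)^n|\xi|$ and the following property. Let $B$, $\fb$, $\cO$ be as in Section \ref{S:prelim}, and let $\fr\subset O_F$ be a nonzero ideal. Let $\fn$ be the product of the primes of $F$ which divide $\Pi$ but not $d\fr$, and let $\omega$ be their number. Define
\[ \Gamma=\{\gamma\in\cO^1:\ \gamma\equiv1\bmod\fq\fr\cO,\ \text{ and }\gamma\equiv\pm1\bmod\fp\cO\text{ for each prime }\fp\mid\fn\text{ of }F\}, \]
where the sign may depend on $\fp$, and put
\[ Q=\Nm(\fq)\,\Nm(\fr\fn)^2\,\Nm(\fd)^{1/2},\qquad L=2\log Q-31n. \]
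If $L>0$, then $\Gamma$ is a torsion-free normal subgroup of $\cO^1$, and $M=\HH^3/\Gamma$ satisfies
\[ \sys(M)\ge L,\qquad\vol(M)\le2^{-\omega}\Delta_F^3\,\Nm(\fb)\,Q^3. \]
\end{prop}

Eliminating $Q$ gives
\begin{equation}\label{E:gain}
L-\tfrac23\log\vol(M)\ \ge\ \tfrac23\,\omega\log2-2\log\Delta_F-\tfrac23\log\Nm(\fb)-31n.
\end{equation}
Granting the proposition, we prove the first theorem.

\begin{closedthm}
There are closed, orientable, arithmetic hyperbolic $3$--manifolds $M_j$ with $\vol(M_j)\to\infty$ and $\sys(M_j)\ge(\frac23+\frac1{1000})\log\vol(M_j)$.
\end{closedthm}

\begin{proof}
Let $T$ consist of the $m=1006$ odd primes below $8000$, and put $x=1.6\times10^7$. By partial summation and \eqref{E:RR}, the number of primes $p\le x$ congruent to $13$ or $17$ modulo $20$ is at least
\[ \frac{\Theta(x)}{\log x}+\frac1{\log^2x}\int_0^x\frac{\Theta(y)}y\,dy\ \ge\ \frac{3{,}983{,}400}{16.59}+\frac{3{,}966{,}800}{16.59^2}\ >\ 254{,}000. \]
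Let $S=S_0$ consist of $250{,}000$ of them, all larger than $8000$. Then $\log\Pi\le\Theta(x)\le4{,}016{,}600$. Since $252{,}012<1005^2/4$, Lemma \ref{L:tower} gives fields $F$ of arbitrarily large degree $n$ with
\[ \log\Delta_F\le4065\,n,\qquad\log|\xi|\le2049\,n,\qquad\log|\Nm d|\le4099\,n. \]

Let $B$ be ramified exactly at the $2(n-1)$ real places of $k$, so that $\fb=(1)$, and take $\fr=(1)$. There are $125{,}000\,n$ primes of $F$ dividing $\Pi$. Each has norm greater than $8000^2$, so fewer than $229\,n$ of them divide $d$. Hence $\omega\ge124{,}700\,n$. In particular $L$ is positive and tends to infinity with $n$, and so $\vol(M)\to\infty$. By \eqref{E:gain},
\[ \sys(M)-\tfrac23\log\vol(M)\ge(57{,}600-8130-31)\,n>49{,}400\,n. \]
On the other hand $\Nm(\fn)\le\Pi^n$, so $\log Q\le(4\log\Pi+4110)\,n$ and
\[ \log\vol(M)\le3\log Q+3\log\Delta_F<48{,}300{,}000\,n. \]
The theorem follows from these two inequalities.
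\end{proof}

The ideal $\fq$ comes from an element $u\in k$ which is congruent to $1$ at the primes of $\fn$ but negative at a real place.

\begin{lem}\label{L:u}
There is a nonzero $y\in O_k$ such that $y$ and $u=y/\bar y$ have the following properties.
\begin{enumerate}[1.]
\item $uO_k=\fq^2\bar\fq^{-2}$, where $\fq\subset O_k$ is prime to $\bar\fq$ and $\Nm(\fq)\le(250\,\Pi^2)^n|\xi|$.
\item $y$ has even valuation at every prime of $k$ ramified over $F$.
\item $u\equiv1\pmod{\fp^2}$ locally at each prime $\fp$ of $F$ dividing $\Pi$ but not $d$.
\item $10^{-12}\le|u|\le10^{12}$ at every real place of $k$, and $u<0$ at some real place.
\end{enumerate}
\end{lem}

\begin{proof}
We first work in $\bZ[\varphi]$, the ring of integers of $\bQ(\sqrt5)$. A prime $p\in S$ is inert there. The norm of $\varphi$ is $-1$, a square modulo $p$, so $\varphi$ is a square in $\bZ[\varphi]/p$. Hence there is $\rho\in\bZ[\varphi]$ with $\rho^2\equiv\varphi\pmod{\Pi^2}$. The pairs $(\alpha,\beta)\in\bZ[\varphi]^2$ with $\alpha\equiv\rho\beta\pmod{\Pi^2}$ form a lattice of covolume $5\Pi^4$ in $\bR^4$. Choose a nonzero pair with all four coordinates at most $5^{1/4}\Pi$ in absolute value. Then
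\[ \mu=\alpha^2-\varphi\beta^2=\Pi^2e, \]
where $e\in\bZ[\varphi]$ is nonzero. Both conjugates of $e$ have absolute value less than $4$, and hence greater than $\frac14$. No $p\in S$ divides $\alpha$. Otherwise $p$ would divide $\beta$, and $p^3$ would divide $\mu=(\alpha-\rho\beta)(\alpha+\rho\beta)+(\rho^2-\varphi)\beta^2$. Then $p$ would divide $e$, whose norm is less than $16$ in absolute value.

For $j=0,1,2$ define $a_j,b_j\in\bZ[\varphi]$ by
\[ a_j+b_j\sqrt\varphi=(\alpha+\beta\sqrt\varphi)^2(\varphi+\sqrt\varphi)^j. \]
Since $\varphi^2-\varphi=1$, we have $a_j^2-\varphi b_j^2=\mu^2$. All conjugates of $\alpha+\beta\sqrt\varphi$ have modulus at most $3.4\,\Pi$, and those of $\varphi+\sqrt\varphi$ have modulus at most $2.9$. So at both places of $\bQ(\sqrt5)$,
\[ |a_j|,\,|b_j|\le125\,\Pi^2\le500|\mu|. \]
For $j<j'$ the determinant $a_jb_{j'}-a_{j'}b_j$ equals $\mu^2$ or $2\varphi\mu^2$, and so has absolute value at least $\mu^2$ at both places. Thus at each place at most one $j$ has $|b_j|<|\mu|/1000$. Fix $j$ with $|b_j|\ge|\mu|/1000$ at both places, and write $a=a_j$ and $b=b_j$. We set
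\[ y=a+\varphi b\xi+\mu\theta. \]
Using $a^2-\varphi b^2=\mu^2$ and $\theta^2=1-\varphi\xi^2$, we find
\begin{equation}\label{E:yy}
y\bar y=\varphi\,(b+a\xi)^2.
\end{equation}

At a real place of $k$, \eqref{E:xi} gives $|y|,|\bar y|\le502|\mu|$ and $|b+a\xi|\ge9\cdot10^{-4}|\mu|$. So $y\ne0$, and both $u=y^2/(y\bar y)$ and its inverse are at most $10^{12}$ in absolute value. By \eqref{E:yy}, $u$ has the same sign as $\varphi$, which is negative at some real place. This proves 4.

As $\varphi$ is a unit, \eqref{E:yy} shows that every valuation of $u=y^2/(y\bar y)$ is even. Since $u\bar u=1$, the ideal $uO_k$ has the form in 1. Moreover $\fq^2$ divides $y$, so $\Nm(\fq)\le|\Nm_{F/\bQ}(b+a\xi)|\le(250\,\Pi^2)^n|\xi|$. At a ramified prime, $y$ and $\bar y$ have the same valuation as $b+a\xi\in F$. This is even, which proves 2.

For 3, reduce the definition of $a+b\sqrt\varphi$ modulo $p\in S$, sending $\sqrt\varphi$ to $-\rho$ and then to $\rho$. We get $a-\rho b\equiv0$ and $a+\rho b\not\equiv0$. So $b$ is prime to $p$, and $b+a\xi\equiv b(1+\rho\xi)$. Since $(1+\rho\xi)(1-\rho\xi)\equiv d$, equation \eqref{E:yy} shows that $y\bar y$ is prime to any $\fp\mid p$ not dividing $d$. Now $u-1=2\mu\theta/\bar y$, and $\Pi^2$ divides $\mu$.
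\end{proof}

\begin{proof}[Proof of Proposition \ref{P:main}]
Take $y$, $u$ and $\fq$ from Lemma \ref{L:u}. By parts 1 and 3, $\fq$ is prime to $\fn$. Thus $\Gamma$ is the preimage of a central subgroup of order $2^\omega$ in the norm one group of $\cO/\fq\fr\fn\cO$. In particular it is normal. By \eqref{E:covol}, \eqref{E:order} and \eqref{E:disc},
\[ \vol(\HH^3/\Gamma)\le\frac{8^{3n/2}\zeta(2)^{2n}}{(4\pi^2)^{2n-1}}\cdot2^{-\omega}\Delta_F^3\,\Nm(\fb)\,Q^3, \]
and the first factor is less than $1$ because $n\ge2$.

Now let $1\ne\gamma\in\Gamma$ have trace $t$ and translation length $\lambda\ge0$, and consider
\[ X=(t-2)-u\,(\bar t-2). \]
Both $t-2$ and $\bar t-2$ are strictly negative at every real place. At a place where $u<0$ we therefore have $X<0$. So $X\ne0$.

\smallskip
\noindent{\bf Claim.} $|\Nm X|\ge Q^2$.

By \eqref{E:trace}, $t-2\in\fq^2\fr^2$ and $\bar t-2\in\bar\fq^2\fr^2$. Hence $X\in\fq^2\fr^2$. If $\fp\mid\fn$ then $t\equiv\pm2\pmod{\fp^2O_k}$, and since $\fp$ is an ideal of $F$, the same congruence holds for $\bar t$ with the same sign. As $u\equiv1$, we get $X\equiv0\pmod{\fp^2O_k}$ whichever sign occurs. Thus $X\in(\fq\fr\fn)^2$.

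Next let $\fP$ be a prime of $k$ above $\fd$. The element $\bar yX=\bar y(t-2)-y(\bar t-2)$ changes sign under conjugation, so it lies in $\theta F$ and has odd valuation at $\fP$. By part 2 of the lemma, $X$ has odd valuation at $\fP$. The ideal $(\fq\fr\fn)^2$ has even valuation there, so $X$ is divisible by one more factor of $\fP$. Taking norms gives $|\Nm X|\ge\Nm(\fq)^2\Nm(\fr\fn)^4\Nm(\fd)$, as claimed.

\smallskip
The real places of $k$ come in $n-1$ conjugate pairs. Each pair contributes at most
\[ 16(1+|u|)(1+|u|^{-1})<e^{31} \]
to $|\Nm X|$. At the complex place $|u|=1$ and $|t-2|\le4e^{\lambda/2}$, so $|X|^2\le64e^\lambda$. Therefore $Q^2\le e^{31n+\lambda}$, that is, $\lambda\ge L$. If $L>0$, every nontrivial element of $\Gamma$ is thus loxodromic with translation length at least $L$.
\end{proof}

\section{Knots in Manifolds}\label{S:knots}

We say that a closed geodesic $K$ in a closed orientable hyperbolic $3$--manifold $M$ is \emph{$D$--isolated} if $\sys(M)\ge D$, the length of $K$ is at most $D^2$, and distinct lifts of $K$ to $\HH^3$ are at distance at least $D$. Such a geodesic is a knot with an embedded open tube of radius $D/2$. In Section \ref{S:tubes} we prove the following.

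\begin{prop}\label{P:tubes}
There is $\varepsilon_0>0$ such that, for arbitrarily large $D$, some closed orientable hyperbolic $3$--manifold $M'$ with $D\ge(\frac23+\varepsilon_0)\log\vol(M')$ contains a $D$--isolated geodesic.
\end{prop}

We use it to prove the second theorem. The interpolation below is a standard one. It is applied to Margulis tubes in \cite{HJ}, whereas our core geodesics are long.

\begin{knotthm}
There are a constant $\varepsilon>0$, closed orientable hyperbolic $3$--manifolds $M_j$ with $\vol(M_j)\to\infty$, and hyperbolic knots $K_j\subset M_j$, such that $\vol(M_j\setminus K_j)=(1+o(1))\vol(M_j)$ and $\sys(M_j\setminus K_j)\ge(\frac23+\varepsilon)\log\vol(M_j\setminus K_j)$.
\end{knotthm}

\begin{proof}
Let $K\subset M$ be $D$--isolated. We show that, as $D\to\infty$, the complement $M\setminus K$ is hyperbolic, has volume $(1+o(1))\vol(M)$, and has systole length at least $(1-o(1))D$. By Proposition \ref{P:tubes}, this proves the theorem for any $\varepsilon<\varepsilon_0$.

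On the tube $r<D/2$ about $K$, the metric is $dr^2+\sinh^2r\,d\vartheta^2+\cosh^2r\,dz^2$. Put $r_0=\sqrt D$. Fix a smooth function $\chi:\bR\to[0,1]$ which is $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. Replace the tube by $(-\infty,D/2)\times T^2$ with the metric
\[ dr^2+\tfrac14\bigl(e^r-\chi(r-r_0)e^{-r}\bigr)^2d\vartheta^2+\tfrac14\bigl(e^r+\chi(r-r_0)e^{-r}\bigr)^2dz^2. \]
This defines a complete metric $\bar g$ on $M\setminus K$ which agrees with the old one outside $U=\{r\le r_0\}$. The volume changes by $O(D^2e^{2r_0})$. This is $o(\vol(M))$, since $M$ contains an embedded ball of radius $D/2$.

The metric $\bar g$ is hyperbolic outside the shell $\{r_0-1\le r\le r_0\}$. On the shell, the curvatures are $-1+O(e^{-2r_0})$ and $|\nabla\Ric|=O(e^{-2r_0})$. The shell has volume $O(D^2e^{2r_0})$, so
\[ \int|\Ric+2\bar g|^2=O(D^2e^{-2\sqrt D})\longrightarrow0. \]
Every essential loop within distance $1$ of the shell has length at least a constant times $e^{r_0}$, so the shell lies in the thick part. By Theorem \ref{T:HJ}, $\bar g$ is $(1+o(1))$--bilipschitz to a hyperbolic metric on $M\setminus K$.

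It remains to show that an essential, non-peripheral loop has $\bar g$--length at least $D-2r_0$. Such a loop cannot lie in the region $r<D/2$. So if it meets $U$, it has length at least $2(D/2-r_0)$. Suppose it misses $U$ and has length less than $D$. It is then null-homotopic in $M$, and it lifts to a loop in an open ball of radius $D/2$ in $\HH^3$. This ball meets at most one lift of $K$. Hence the loop is homotopic in $M\setminus K$ to a power of the meridian, a contradiction.
\end{proof}

\section{Geodesics with Large Tubes}\label{S:tubes}

This section proves Proposition \ref{P:tubes}. Let $m$ be a large integer. In Lemma \ref{L:tower}, let $S_0$ consist of the smallest $\lfloor m^2/5\rfloor$ permitted primes, and let $S$ consist of the smallest $\lfloor m^{3/2}\rfloor$ of these. All are less than $m^3$. We keep the notation of Section \ref{S:closed} and put
\[ \tau=nm\log m,\qquad Y=n\log\Pi,\qquad\text{so that}\quad nm^{3/2}\le Y\le3nm^{3/2}\log m. \]
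All implied constants in this section are absolute. By taking $m$ large, independently of $n$, we can therefore make every term $O(\tau\log m)$ smaller than any given multiple of $nm^{3/2}$. We do so without further comment.

Note that $\log\Delta_F=O(\tau)$. The integers $\xi$ and $\theta$ are $O(1)$ at the real places of $k$ and $e^{O(\tau)}$ at the complex place. So any fixed integer polynomial in $\xi$ and $\theta$ has norm at most $e^{O(\tau)}$.

\subsection*{A sequence of planes}

Put $s=\xi(1+\theta)$. At the real places $|s|<1$. At the complex place $|s|\ge10^7$, and $s$ is neither real nor purely imaginary. Let $B$ be the quaternion algebra over $k$ with
\[ i^2=s^2-1,\qquad j^2=\bar s^2-1,\qquad ij=-ji. \]
It is ramified at all real places. Let $\cO$ be a maximal order containing $\cO_0=O_k[i,j]$, and set $f=2(s^2-1)(\bar s^2-1)\in O_F$. Then $\fb$ divides $f$, so $\log\Nm(\fb)=O(\tau)$. Taking traces against $1,i,j,ij$ shows that $f\cO\subset\cO_0$.

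Let $x\mapsto x^\dagger$ be the anti-automorphism of $B$ which is conjugation on $k$ and has $i^\dagger=-j$, $j^\dagger=-i$. It is an involution preserving $\cO_0$. Its fixed set is the $4$--dimensional $F$--vector space
\[ E=\{x_0+zi-\bar zj+x_1ij:\ x_0,x_1\in F,\ z\in k\}, \]
on which
\[ \nrd=x_0^2-(s^2-1)z^2-(\bar s^2-1)\bar z^2+(s^2-1)(\bar s^2-1)x_1^2. \]
Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form with $\langle x,x\rangle=2\nrd(x)$. It takes integral values on $\cO_0$. On $E$ it has signature $(3,1)$ at the identity embedding of $F$ and is positive definite at all the others. The group $\cO^1$ acts on $E$ by the isometries $\gamma\cdot x=\gamma x\gamma^\dagger$. This is a form of the usual action of $\mathrm{SL}_2(\mathbb C)$ on Hermitian matrices, and it identifies $\HH^3$ with the set of negative lines in $E\otimes_F\bR$.

Consider $g=s+i\in\cO^1$. It is loxodromic. Let $A$ be its axis, $\ell$ its translation length and $\psi$ its rotation angle. The properties of $s=\frac12\tr g$ give
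\[ 10\le\ell=O(\tau),\qquad\psi\notin\pi\bZ. \]
For $c\in\bZ$ let $v_c=g^c\cdot1\in E\cap\cO_0$, and let $P_c\subset\HH^3$ be the plane orthogonal to $v_c$.

\begin{lem}\label{L:planes}
Any four consecutive $v_c$ form an $O_F$--basis of the same lattice $\Lambda\subset E\cap\cO_0$. The plane $P_c$ crosses $A$ at a point $o_c=g^co_0$, and the orthogonal projection of $P_c$ to $A$ lies within distance $1$ of $o_c$.
\end{lem}

\begin{proof}
Write $g^c=x+x'i$ with $x,x'\in k$. Then $v_c=(x+x'i)(\bar x-\bar x'j)$, so
\begin{equation}\label{E:gram}
\langle v_c,v_0\rangle=\tr v_c=2x\bar x=\tfrac12|\tr g^c|^2=\cosh c\ell+\cos c\psi.
\end{equation}
The space $E\otimes_F\bR$ is the orthogonal sum of a Lorentzian plane, on which $g$ has eigenvalues $e^{\pm\ell}$, and a positive plane, which $g$ rotates by $\psi$. By \eqref{E:gram}, the components of $v_0$ in both planes are unit vectors. Since $\psi\notin\pi\bZ$, neither component is an eigenvector, and so $v_0,\dots,v_3$ are independent. The characteristic polynomial of $g$ on $E$ has coefficients in $O_F$ and constant term $1$. This gives the first assertion.

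A point of $P_0$ at distance $r$ from $A$, whose projection is at distance $p$ from $o_0$, satisfies $\cosh r\sinh p\le\sinh r$, because the two components of $v_0$ have equal length. Hence $\sinh p<1$ and $p<1$.
\end{proof}

As $\ell\ge10$, it follows that every geodesic segment from $P_c$ to $P_{c+3}$ passes within distance $1$ of $o_{c+1}$. Let $G\in O_F$ be the Gram determinant of $v_0,\dots,v_3$. By \eqref{E:gram} it is a fixed integer polynomial in $s$ and $\bar s$, so $\log|\Nm G|=O(\tau)$.

\subsection*{The level}

For an ideal $\fc\subset O_F$, let $\mathrm O(\fc)$ be the group of isometries $h$ of $\Lambda$ with $(h-1)\Lambda\subset\fc\Lambda$. These isometries need not come from $\cO^1$, so \eqref{E:trace} does not apply to them. The next lemma is a substitute. Let $R$ be the power of $3$ with $\Pi^3\le R<3\Pi^3$, so that $R^n\ge e^{3Y}$.

\begin{lem}\label{L:level}
There is an ideal $\fa\subset O_F$ with $\log\Nm(\fa)=O(\tau\log m)$ such that every $h\ne1$ in $\mathrm O(R\fa)$ moves every point of $\HH^3$ a distance at least $12Y-O(n)$.
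\end{lem}

\begin{proof}
For $h\in\mathrm O(R)$ put $\delta(h)=\det(1+h)$. Since $\det h=\pm1$ is congruent to $1$ modulo $3$, it equals $1$. Expanding this determinant shows that the trace of $h-1$ is divisible by $R^2$, and hence $\delta(h)\equiv16\pmod{R^2}$. At the definite places $\delta(h)\in[0,16]$, with $\delta(h)=16$ only if $h=1$. Let $\cZ$ be the set of values $\delta(h)$, for $h\in\mathrm O(R)$, which satisfy $|\delta(h)|<(R^4/64)^n$.

\smallskip
\noindent{\bf Claim.} $|\cZ|\le e^{O(\tau)}$.

By Zassenhaus's formula \cite{Za}, the nonzero number $\delta(h)$ represents the spinor norm of $h$ in $F^\times/F^{\times2}$. At a prime not dividing $2G$ the lattice $\Lambda$ is unimodular, so this spinor norm has even valuation \cite[92:5]{OM}. There are $O(\tau)$ primes dividing $2G$. By Minkowski's bound, the class number of $F$ is at most the number of ideals of norm at most $\Delta_F^{1/2}$, and so at most $\zeta_F(2)\Delta_F=e^{O(\tau)}$. By the unit theorem, the values $\delta(h)$ therefore lie in at most $e^{O(\tau)}$ square classes.

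Fix $\delta_0\in\cZ$, and write each $\delta\in\cZ$ in its square class as $w^2\delta_0$ with $w\in F$. At each prime above $3$ we have $w\equiv\pm1\pmod{R^2}$, and there are at most $2^n$ patterns of signs. Suppose that $\delta=w^2\delta_0$ and $\delta'=w'^2\delta_0$ have the same pattern. For suitable square roots,
\[ (w-w')^2\delta_0=(\sqrt\delta-\sqrt{\delta'})^2. \]
This number is thus an element of $O_F$ divisible by $R^4$. Its absolute value is less than $4(R^4/64)^n$, and its other conjugates are at most $64$ in absolute value. Its norm is then less than $R^{4n}$ in absolute value, so it is zero and $\delta=\delta'$. This proves the claim.

\smallskip
For $\delta\in\cZ\setminus\{16\}$, the integer $\delta-16$ has norm at most $e^{O(Y)}$, and so has $O(Y)$ prime divisors. There are at least $nm^2/11$ primes of $F$ above $S_0$, so fewer than half of them divide $\delta-16$. By averaging, given any collection of these integers, some prime above $S_0$ divides fewer than half of them. Repeating this $O(\tau)$ times, we obtain a product $\fa$ of $O(\tau)$ primes, each of norm less than $m^6$, which divides none of them.

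Let $1\ne h\in\mathrm O(R\fa)$. Then $\delta(h)\ne16$ and $\fa$ divides $\delta(h)-16$. So $\delta(h)\notin\cZ$, and $|\delta(h)|\ge64^{-n}e^{12Y}$. If $\lambda$ is the infimal displacement of $h$ on $\HH^3$, then the eigenvalues of $h$ have moduli $e^\lambda,e^{-\lambda},1,1$. Hence $|\delta(h)|\le16e^\lambda$, and the lemma follows.
\end{proof}

We now apply Proposition \ref{P:main} to $\cO$ with $\fr=fGR\fa$, obtaining $\Gamma$, $M$ and $L$. We have $3Y\le\log\Nm(\fr)\le3Y+O(\tau\log m)$, $\log\Nm(\fn)\le Y$ and $\log\Nm(\fq)\le2Y+O(\tau)$. Also $\omega\ge n|S|/2-O(\tau\log m)$, since only the primes dividing $dfG\fa$ are omitted from $\fn$. Using \eqref{E:gain} and $\frac13\log2>0.23$, we get
\begin{equation}\label{E:L}
11Y\le L\le21Y,\qquad L\ge\tfrac23\log\vol(M)+0.22\,nm^{3/2}.
\end{equation}

The group $\Gamma$ acts on $E$ through $\mathrm O(R\fa)$. Indeed, if $\gamma\in\Gamma$ then $\gamma-1\in GR\fa\cO_0$. So for $x\in\Lambda$, the inner product of $\gamma\cdot x-x$ with each $v_c$ lies in $GR\fa$. By Cramer's rule, $\gamma\cdot x-x\in R\fa\Lambda$. The next lemma is a version of the argument by which Millson \cite{Mi} embedded totally geodesic hypersurfaces in congruence covers.

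\begin{lem}\label{L:gap}
Let $\gamma,\gamma'\in\Gamma$ and $|c-c'|\le3$. If $\dist(\gamma P_c,\gamma'P_{c'})\le2Y$, then $\langle\gamma\cdot v_c,\gamma'\cdot v_{c'}\rangle=\langle v_c,v_{c'}\rangle$.
\end{lem}

\begin{proof}
The difference of the two sides lies in $RO_F$. All four vectors satisfy $\langle v,v\rangle=2$. So the difference has absolute value at most $4$ at the definite places, and at most $2\cosh2Y+e^{O(\tau)}$ at the identity. Its norm is less than $e^{3Y}\le R^n$ in absolute value, so it vanishes.
\end{proof}

Take $c=c'=0$. If $\gamma P_0$ is within distance $2Y$ of $P_0$, then $\gamma\cdot v_0-v_0$ is isotropic, and hence zero because $E$ has a definite place. So $P_0$ projects to a closed, embedded, two-sided, totally geodesic surface $\Sigma_0\subset M$. Since $g$ normalizes $\Gamma$, it acts on $M$, and $P_c$ projects to $\Sigma_c=g^c\Sigma_0$.

Next take $c'=c+1$. The distance between two planes is determined by the inner product of their normals, so
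\[ \dist(\Sigma_c,\Sigma_{c+1})\ge\min\{2Y,\ell-2\}\ge1. \]
Finally, the segment $[o_c,o_{c+1}]$ has length $\ell<2Y<L$. It therefore projects to an embedded arc in $M$ which meets $\Sigma_c\cup\Sigma_{c+1}$ only at its ends.

\subsection*{The chain}

For $c\in\bZ$, let $W_c$ be a copy of $M$ cut open along $\Sigma_c\cup\Sigma_{c+1}$. Glue $W_{c-1}$ to $W_c$ crosswise along $\Sigma_c$. That is, each of the two sides of $\Sigma_c$ in $W_{c-1}$ is attached to the opposite side of $\Sigma_c$ in $W_c$. The result is a covering space of $M$, and $g$ induces an isometry of it taking $W_c$ to $W_{c+1}$.

The images of the arcs $[o_c,o_{c+1}]$ in the pieces $W_c$ join up to form a properly embedded geodesic line $K_\infty$. Let $M_\infty$ be the component containing this line. We may write $M_\infty=\HH^3/\Gamma_\infty$, where $\Gamma_\infty<\Gamma$ is normalized by $g$, and $A$ projects homeomorphically onto $K_\infty$. Put $J=\lceil L\rceil$ and define
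\[ M'=M_\infty/\langle g^J\rangle,\qquad K=K_\infty/\langle g^J\rangle. \]
Then $M'$ is a closed orientable hyperbolic manifold with $\vol(M')\le J\,\vol(M)$, and $K$ is a closed geodesic of length $J\ell$. The lifts of $K$ to $\HH^3$ are the distinct lines $\gamma A$, for $\gamma\in\Gamma_\infty$.

A closed geodesic of $M'$ either lifts to a closed geodesic of $M_\infty$, and so projects to one of $M$, or crosses all $J$ pieces. In both cases it has length at least $L$. Thus $\sys(M')\ge L$.

We now show that the lifts of $K$ are far apart. The reason is that a path can move quickly along the chain only by following a translate of $A$ under $\mathrm O(R\fa)$. By Lemma \ref{L:level}, reaching such a translate and returning from it takes too long.

\begin{lem}\label{L:tube}
For all $1\ne\gamma\in\Gamma_\infty$ we have $\dist(A,\gamma A)\ge L-71\ell$.
\end{lem}

\begin{proof}
Since $K$ is compact, we can choose $\gamma\ne1$ and $x,x'\in A$ minimizing $\dist(x,\gamma x')$. Suppose the segment $\beta=[x,\gamma x']$ has length $|\beta|<L-71\ell$. After exchanging the two ends and conjugating by a power of $g$, we may assume that $x\in[o_0,o_1]$ and $x'\in[o_e,o_{e+1}]$ for an integer $e\ge0$. From
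\[ L\le\dist(x,\gamma x)\le|\beta|+(e+1)\ell \]
we get $e\ge71$. The image of $\beta$ in $M_\infty$ runs from $W_0$ to $W_e$. In particular $\beta$ has positive length, and by minimality it is perpendicular to $A$ and to $\gamma A$.

For $1\le c\le e$, let $x_c$ be the first point of $\beta$ whose image lies in $W_{c-1}\cap W_c$. These points occur in order along $\beta$, and $x_c\in\gamma_cP_c$ for some $\gamma_c\in\Gamma$. Call $c$ \emph{good} if $\dist(x_c,x_{c+3})\le2Y$.

Suppose $c$ is good. By Lemma \ref{L:gap}, the four vectors $\gamma_b\cdot v_b$ with $c\le b\le c+3$ have the same Gram matrix as the basis $v_c,\dots,v_{c+3}$ of $\Lambda$. They are also congruent to this basis modulo $R\fa\Lambda$. So there is $h_c\in\mathrm O(R\fa)$ with $h_cv_b=\gamma_b\cdot v_b$ for these four values of $b$. The segment $[x_c,x_{c+3}]$ joins $h_cP_c$ to $h_cP_{c+3}$, and therefore passes within distance $1$ of $h_co_{c+1}$.

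As $|\beta|<21Y$, one of the eleven indices $2,5,\dots,32$ is good; call it $c$. All of $\beta$ projects orthogonally to the point $x\in A$, and $\dist(x,o_c)\ge\ell$. By Lemma \ref{L:planes}, $\beta$ misses $P_c$. Since it meets $h_cP_c$, we have $h_c\ne1$. Now $\dist(x,o_{c+1})=O(\tau)$, so Lemma \ref{L:level} gives
\[ \dist(x,x_{c+3})\ge\dist(o_{c+1},h_co_{c+1})-O(\tau)\ge12Y-O(\tau). \]

In the same way, one of the eleven indices $e-34,e-31,\dots,e-4$ is good; call it $c'$. Projecting to $\gamma A$ shows that $\beta$ misses $\gamma P_{c'}$. So $\gamma^{-1}h_{c'}$ is a nontrivial element of $\mathrm O(R\fa)$, and
\[ \dist(x_{c'},\gamma x')\ge\dist(h_{c'}o_{c'+1},\gamma o_{c'+1})-O(\tau)\ge12Y-O(\tau). \]
Since $c+3\le35\le c'$, these two subsegments of $\beta$ do not overlap. Hence $|\beta|\ge24Y-O(\tau)>21Y\ge L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:tubes}]
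Put $D=L-71\ell$. Since $\ell=O(\tau)$ and $L\ge11Y$, we have $J\ell\le D^2$. So $K\subset M'$ is $D$--isolated by Lemma \ref{L:tube}. As $\log J=O(\tau)$, inequality \eqref{E:L} gives
\[ D\ge\tfrac23\log\vol(M')+\tfrac15\,nm^{3/2}. \]
In particular $\log\vol(M')\le\frac32L\le96\,nm^{3/2}\log m$, and so
\[ D\ge\left(\frac23+\frac1{480\log m}\right)\log\vol(M'). \]
Fix $m$ large enough for all the estimates of this section, and let $n\to\infty$. Then $D\to\infty$, and the proposition holds with $\varepsilon_0=1/(480\log m)$.
\end{proof}

\end{document}
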